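\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CAT}{{\rm CAT(0)}}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\isom}{Isom}

\begin{document}

\title{Retracts of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a retract of a $\CAT$ group need not be $\CAT$, or even quasi-isometric to a $\CAT$ group. This is deduced from a restriction on the angles between commuting subgroups of $\CAT$ groups. We also construct a retract of a cocompactly cubulated group that is not virtually cocompactly cubulated.
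\end{abstract}

\maketitle

\section{Introduction.}

A group is $\CAT$ if it acts \emph{geometrically}, that is, properly and cocompactly by isometries, on a proper $\CAT$ space. A subgroup $G\leq\Gamma$ is a \emph{retract} if some homomorphism $\Gamma\to G$ restricts to the identity on $G$. This paper is concerned with the following question.
\begin{equation}\tag{$\ast$}\label{question}
\text{\emph{Is every retract of a $\CAT$ group itself a $\CAT$ group?}}
\end{equation}

Retracts of hyperbolic groups are hyperbolic, and retracts of semihyperbolic groups, in the sense of \cite{AB}, are semihyperbolic. Question~\eqref{question} also has a positive answer for direct factors \cite{Hosaka}. The same goes for retracts of fundamental groups of compact non-positively curved $2$--complexes, all of whose finitely presented subgroups are $\CAT$ \cite[Theorem~II.5.27]{BH}. To our knowledge, the general case has remained open.

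The difficulty is that the classical ways of showing that a group is not $\CAT$ do not apply to retracts. The translation-length arguments of Gersten \cite{Gersten} and Kapovich--Leeb \cite{KaL96} show that certain groups do not even embed in $\CAT$ groups. Subgroups of $\CAT$ groups can fail to be $\CAT$ because of their finiteness properties \cite{BB}, their Dehn function \cite{ABDDY}, or their conjugacy problem, but a retract is as well behaved as the ambient group in all three respects.

\medskip
We answer Question~\eqref{question} in the negative. The simplest counterexample is
\[G_1=\big\langle\, F(a_0,a_1)\times F(b_0,b_1),\ s \ \big|\ sa_1s^{-1}=a_1b_1 \,\big\rangle,\]
where $F(\cdot)$ denotes the free group on the given basis. This group is not $\CAT$, but it becomes $\CAT$ when we add one generator commuting with $a_0,a_1,b_0,b_1$. It is the first term of a sequence of examples that require ambient groups of larger and larger dimension:

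\begin{corintro}\label{cor:retract}
For every $n\geq 1$, there is a group $G_n$ with a finite $2$--dimensional classifying space such that:
\begin{enumerate}
\item $G_n$ is a retract of the fundamental group of a compact, non-positively curved, piecewise Euclidean complex of dimension $n+2$;
\item no finite-index subgroup of $G_n$ is $\CAT$;
\item every $\CAT$ group containing $G_n$ also contains $\Z^{n+2}$.
\end{enumerate}
\end{corintro}

By the result on $2$--complexes quoted above, the ambient complex for $G_1$ has the least possible dimension. If we allow retracts of higher dimension, the failure persists throughout a quasi-isometry class:

\begin{corintro}\label{cor:qi}
There is a torsion-free $\CAT$ group with a retract that is not quasi-isometric to any $\CAT$ group.
\end{corintro}

\medskip
{\bf Angles between commuting subgroups.}
Both corollaries rest on a general property of geometric actions. We write $|g|$ for the translation length of an isometry $g$.

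\begin{defn}
For commuting isometries $g,h$ of a $\CAT$ space, we set
\[(g|h):=\tfrac{1}{2}\big(|gh|^2-|g|^2-|h|^2\big).\]
\end{defn}

When $g$ and $h$ translate a common flat, this is the inner product of their translation vectors. We say that two subgroups \emph{commute} if each element of one commutes with each element of the other.

\begin{thmintro}\label{thm:angles}
Let $\Lambda$ act geometrically on a proper $\CAT$ space, and let $A,B\leq\Lambda$ be commuting, finitely generated subgroups. Let $Z\simeq\Z^k$, with $k\geq 0$, be maximal among the free abelian subgroups of $\Lambda$ that centralise $AB$. Then there is a homomorphism $\tau\colon AB\to\R^k$ such that
\[(a|b)=\tau(a)\cdot\tau(b)\qquad\text{for all $a\in A$ and $b\in B$.}\]
In particular, if $AB$ has finite centraliser, then $(a|b)=0$ for all $a\in A$ and $b\in B$.
\end{thmintro}

What matters for us is that the conclusion depends on the ambient group. If the relations of a group force $A$ and $B$ not to be orthogonal, then every $\CAT$ group containing it must have elements centralising $AB$. A retraction is free to kill these elements.

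The ingredients of Theorem~\ref{thm:angles} are classical. The case $k=0$ can be obtained by combining Monod's splitting theorem \cite{Monod} with the work of Ruane \cite{Ruane} and Swenson \cite{Swenson} on centralisers, although we will give a short direct argument. The device of prescribing translation lengths through HNN extensions comes from \cite{Gersten}. Brady--Crisp \cite{BC} and Bridson \cite{Bridson} showed that some $2$--dimensional $\CAT$ groups need a third dimension in order to act; in our examples, the extra dimensions also require extra group elements. For a recent example of a group that is not $\CAT$ in the different context of Artin groups, see \cite{OpenAI}.

Counterexamples to Question~\eqref{question} can also be found inside right-angled Artin groups. Recall that the \emph{Bestvina--Brady group} of a finite flag complex is the kernel of the homomorphism from the associated right-angled Artin group to $\Z$ that sends each standard generator to $1$.

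\begin{corintro}\label{cor:bb}
There is a contractible, $2$--dimensional flag complex with seven vertices whose Bestvina--Brady group is a retract of a $\CAT$ group, but is not virtually $\CAT$.
\end{corintro}

Finally, we consider Question~\eqref{question} for \emph{cocompactly cubulated} groups, meaning those that act geometrically on $\CAT$ cube complexes. Hagen showed that this property can be lost in passing to a retract of a crystallographic group \cite{Hagen}. His examples are virtually abelian, so they regain it in a finite-index subgroup. By amalgamating such an example with a Burger--Mozes simple group, we obtain the following. The proof is independent of Theorem~\ref{thm:angles}.

\begin{thmintro}\label{thm:cubical}
There is a compact non-positively curved cube complex whose fundamental group has a retract that is not virtually cocompactly cubulated.
\end{thmintro}

We do not know whether retracts of cocompactly cubulated groups are always $\CAT$. Nor do we know whether retracts of $\CAT$ groups are always quasi-isometric to $\CAT$ \emph{spaces}.

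\medskip
{\bf Outline.} Section~\ref{sec:prelims} recalls what we need on $\CAT$ groups and coarse geometry. Theorem~\ref{thm:angles} is proved in Section~\ref{sec:commuting}. In Section~\ref{sec:examples}, we construct two families of retracts and obtain Corollaries~\ref{cor:retract} and~\ref{cor:bb}. Section~\ref{sec:qi} studies the quasi-isometries of one group from the second family, which leads to Corollary~\ref{cor:qi}. Section~\ref{sec:cubical} contains the proof of Theorem~\ref{thm:cubical}.

\tableofcontents

\section{Preliminaries.}\label{sec:prelims}

\subsection{CAT(0) groups.}

All $\CAT$ spaces in this paper are proper. Our general reference is \cite{BH}.

Let $\Lambda$ act geometrically on a $\CAT$ space $X$. For $g\in\Lambda$, the infimum $|g|=\inf_x d(x,gx)$ is attained on a closed convex subset $\Min(g)$. It is positive exactly when $g$ has infinite order, in which case $g$ translates an axis. We have $|g^m|=|m|\,|g|$ and $|hgh^{-1}|=|g|$. Translation lengths do not change if we restrict to a nonempty, invariant, closed convex subset. For a product of two isometries acting on a product of two spaces, the squares of the translation lengths add up. All this can be found in \cite[Chapter~II.6]{BH}.

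We will also use the following results.

\begin{thm}\label{thm:classical}
Let $\Lambda$ act geometrically on a $\CAT$ space $X$.
\begin{enumerate}
\item If $Z\leq\Lambda$ is isomorphic to $\Z^k$, then $\Min(Z):=\bigcap_{z\in Z}\Min(z)$ is nonempty and splits as $Y\times\R^k$. The group $Z$ acts trivially on $Y$ and as a lattice of translations on $\R^k$. The normaliser of $Z$ preserves $\Min(Z)$ and its splitting \cite[Theorem~II.7.1]{BH}.
\item Every ascending chain of abelian subgroups of $\Lambda$ stabilises \cite[Theorem~II.7.5]{BH}.
\item If $\Lambda$ is infinite, then it has an element of infinite order \cite{Swenson}.
\item The Tits boundary $\partial X$ is a complete ${\rm CAT}(1)$ space \cite[Theorem~II.9.20]{BH}.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:inner}
By part~(1), the restriction of $(\cdot|\cdot)$ to a free abelian subgroup $Z\leq\Lambda$ is bilinear, and it extends to a positive-definite inner product on $Z\otimes\R$. By part~(2), a subgroup $Z$ as in the statement of Theorem~\ref{thm:angles} always exists.
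\end{rmk}

Our $\CAT$ groups will be produced by the standard operation of gluing with a tube; see Proposition~II.11.13 and Theorem~II.11.18 in \cite{BH}.

\begin{lem}\label{lem:gluing}
Let $K$ be a disjoint union of finitely many compact, non-positively curved geodesic spaces. Let $N$ be a circle or a flat torus, and let $\phi_0,\phi_1\colon N\to K$ be local isometries. Then attaching $N\times[0,1]$ to $K$ along $\phi_0$ and $\phi_1$ yields a compact non-positively curved space.
\end{lem}

If $K$ and $N$ are cube complexes and the maps $\phi_i$ are combinatorial, then the result is again a cube complex.

\subsection{Subgroups and quasi-isometries.}

Finitely generated groups carry left-invariant word metrics. We denote by $\mathcal{N}_r(U)$ the closed $r$--neighbourhood of a subset $U$, and we write $U\approx V$ if $U$ and $V$ are at finite Hausdorff distance. A map $f$ is an \emph{$L$--quasi-isometric embedding} if, for all $x,y$, we have
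\[L^{-1}d(x,y)-L\leq d(f(x),f(y))\leq Ld(x,y)+L.\]

The next lemma is well known; compare \cite[Chapter~2]{MSW}.

\begin{lem}\label{lem:coarse}
Let $q\colon G\to\Lambda$ be a quasi-isometry of finitely generated groups. Let $H,K\leq G$ and $H',K'\leq\Lambda$ be subgroups.
\begin{enumerate}
\item For every $r\geq 0$, we have $\mathcal{N}_r(H)\cap\mathcal{N}_r(K)\approx H\cap K$. In particular, $H\approx K$ if and only if $H\cap K$ has finite index in both $H$ and $K$.
\item If $q(H)\approx H'$ and $q(K)\approx K'$, then $q(H\cap K)\approx H'\cap K'$.
\item If $q(H)\approx H'$ and $H$ is finitely generated, then so is $H'$. Moreover, $q|_H$ is at bounded distance from a quasi-isometry $H\to H'$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $g\in\mathcal{N}_r(H)\cap\mathcal{N}_r(K)$ can be written as $g=hu=kv$, where $h\in H$, $k\in K$ and $u,v$ have length $\leq r$. If $g$ and $g'$ give the same pair $(u,v)$, then $g'g^{-1}\in H\cap K$. So the intersection is covered by finitely many right cosets of $H\cap K$, and each of these lies at bounded distance from $H\cap K$. This proves part~(1), and part~(2) follows from it.

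In part~(3), the subgroup $H'$ is a coarsely connected subset of $\Lambda$, so it is finitely generated. A map $H\to H'$ at bounded distance from $q|_H$ is a coarse equivalence, and coarse equivalences between finitely generated groups are quasi-isometries.
\end{proof}

\section{Commuting subgroups of CAT(0) groups.}\label{sec:commuting}

In this section, we prove Theorem~\ref{thm:angles}. We first show that commuting subgroups that are not orthogonal have a common fixed point at infinity, and that such a point yields a centralising element. We then apply this after splitting off the flat of $Z$.

Until Subsection~\ref{subsec:finite-index}, we fix a geometric action of a group $\Lambda$ on a $\CAT$ space $X$.

\subsection{Fixed points at infinity.}

For a finite subset $S\subseteq\Lambda$ and $R\geq 0$, consider
\[X(S,R):=\{x\in X\mid d(x,sx)\leq R\text{ for all }s\in S\}.\]
This set is closed and convex, and it is preserved by the centraliser $C_\Lambda(S)$. The following argument is due to Ruane \cite{Ruane} and Swenson \cite{Swenson}.

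\begin{lem}\label{lem:centraliser}
Let $S\subseteq\Lambda$ be a finite subset.
\begin{enumerate}
\item The centraliser $C_\Lambda(S)$ acts cocompactly on $X(S,R)$ for every $R\geq 0$.
\item If $\langle S\rangle$ fixes a point of $\partial X$, then $C_\Lambda(S)$ has an element of infinite order.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a compact set $K$ with $\Lambda K=X$. Suppose that $gK$ meets $X(S,R)$. Then, for each $s\in S$, the element $g^{-1}sg$ moves some point of $K$ by at most $R$. Since the action is proper, there are only finitely many possibilities for the tuple $(g^{-1}sg)_{s\in S}$. If $g$ and $g'$ give the same tuple, then $g'g^{-1}\in C_\Lambda(S)$. Hence $X(S,R)\subseteq C_\Lambda(S)\cdot(g_1K\cup\dots\cup g_mK)$ for finitely many elements $g_i$, which proves part~(1).

Suppose that $\langle S\rangle$ fixes $\xi\in\partial X$. The displacement of each $s\in S$ is bounded along a ray representing $\xi$, so $X(S,R)$ is unbounded for large $R$. By part~(1), the centraliser is an infinite $\CAT$ group, and Theorem~\ref{thm:classical}(3) applies.
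\end{proof}

\begin{prop}\label{prop:fixed}
Let $A,B\leq\Lambda$ be commuting subgroups. If $(a|b)\neq 0$ for some $a\in A$ and $b\in B$, then $AB$ fixes a point of $\partial X$.
\end{prop}
\begin{proof}
Since $(a^m|b^m)=m^2(a|b)$, we can pass to powers and assume that $\langle a,b\rangle$ is free abelian. Inverting $b$ if necessary, we can also assume that $(a|b)>0$. By Theorem~\ref{thm:classical}(1), the elements $a$ and $b$ translate a flat by nonzero vectors that form an acute angle. Thus, the boundary points
\[\xi:=\lim_{m\to+\infty}a^mx,\qquad\eta:=\lim_{m\to+\infty}b^mx\]
are at Tits distance $<\pi/2$. They do not depend on $x\in X$, so $B$ fixes $\xi$ and $A$ fixes $\eta$.

Let $F\subseteq\partial X$ be the fixed set of $A$. It is closed and $B$--invariant. Geodesics of length $<\pi$ in $\partial X$ are determined by their endpoints, so $F$ contains every such geodesic with endpoints in $F$. Since $\eta\in F$, we have $\delta:=d(\xi,F)<\pi/2$.

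\smallskip
{\bf Claim:} \emph{exactly one point of $F$ is at distance $\delta$ from $\xi$.}

\smallskip\noindent
\emph{Proof of Claim.} Let $p,p'\in F$ be at distance $<\pi/2$ from $\xi$, and let $z\in F$ be their midpoint. Comparison with the unit sphere gives
\[\cos\delta\ \geq\ \cos d(\xi,z)\ \geq\ \frac{\cos d(\xi,p)+\cos d(\xi,p')}{2\cos\big(d(p,p')/2\big)}.\]
Hence $d(p,p')$ tends to $0$ as $d(\xi,p)$ and $d(\xi,p')$ tend to $\delta$. This proves uniqueness and shows that minimising sequences are Cauchy. They converge because $\partial X$ is complete.
\hfill$\blacksquare$

\smallskip
The group $B$ fixes $\xi$ and preserves $F$, so it fixes the point given by the claim. This point lies in $F$, so $A$ fixes it too.
\end{proof}

\subsection{Splitting off a flat.}

\begin{proof}[Proof of Theorem~\ref{thm:angles}]
Let $C$ be the centraliser of $Z$ in $\Lambda$. It contains $A$, $B$ and $Z$. Write $\Min(Z)=Y\times\R^k$ as in Theorem~\ref{thm:classical}(1). The group $C$ preserves this splitting. Its action on $\R^k$ commutes with a lattice of translations, so it is itself by translations. This defines a homomorphism $\tau\colon C\to\R^k$, which maps $Z$ isomorphically onto a lattice.

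\smallskip
{\bf Claim:} \emph{the group $C/Z$ acts geometrically on $Y$.}

\smallskip\noindent
\emph{Proof of Claim.} If $S$ is a basis of $Z$ and $R$ is large, then $\Min(Z)$ is a closed $C$--invariant subset of $X(S,R)$. So cocompactness follows from Lemma~\ref{lem:centraliser}(1).

For properness, let $K\subseteq Y$ be compact, and choose a compact set $Q\subseteq\R^k$ with $0\in Q$ and $Q+\tau(Z)=\R^k$. Each element of $C/Z$ has a representative $c$ with $\tau(c)\in Q$. If $cK$ meets $K$, then $c(K\times Q)$ meets $K\times Q$, and only finitely many $c\in\Lambda$ have this property.
\hfill$\blacksquare$

\smallskip
Let us use the subscript $Y$ for quantities computed in $Y$. Every $c\in C$ satisfies $|c|^2=|c|_Y^2+\|\tau(c)\|^2$. Hence, for $a\in A$ and $b\in B$, we have
\[(a|b)=(a|b)_Y+\tau(a)\cdot\tau(b).\]
It remains to show that $(a|b)_Y$ always vanishes.

Suppose that it does not. We apply Proposition~\ref{prop:fixed} and Lemma~\ref{lem:centraliser}(2) to the action of $C/Z$ on $Y$, recalling that $AB$ is finitely generated. This gives an element $c\in C$ whose image in $C/Z$ has infinite order and centralises the image of $AB$. For every $h\in AB$, the commutator $[c,h]$ then lies in $Z$. It also lies in the kernel of $\tau$, so it is trivial. Thus $\langle Z,c\rangle\simeq\Z^{k+1}$ centralises $AB$, which contradicts the maximality of $Z$.
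\end{proof}

\subsection{Finite-index subgroups.}\label{subsec:finite-index}

To deal with groups that are only virtually $\CAT$, we sum squared translation lengths over conjugates.

\begin{cor}\label{cor:average}
Let $G$ be a virtually $\CAT$ group that does not contain $\Z^3$. Then there is a conjugation-invariant function $N\colon G\to[0,+\infty)$ such that:
\begin{enumerate}
\item $N(g)>0$ if $g$ has infinite order;
\item if $A,B\leq G$ are commuting, finitely generated, non-abelian free subgroups, then $N(ab)=N(a)+N(b)$ for all $a\in A$ and $b\in B$.
\end{enumerate}
\end{cor}
\begin{proof}
Choose a normal subgroup $\Lambda\lhd G$ of finite index $m$ with a geometric action on a $\CAT$ space. For $g,h\in G$, the element $hg^mh^{-1}$ lies in $\Lambda$, and its translation length only depends on $g$ and on the coset $\Lambda h$. We can thus define
\[N(g):=\sum_{\Lambda h\in\Lambda\backslash G}|hg^mh^{-1}|^2.\]
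This function is conjugation-invariant and satisfies~(1).

For~(2), fix $h\in G$ and set $A':=\Lambda\cap hAh^{-1}$ and $B':=\Lambda\cap hBh^{-1}$. These are commuting, finitely generated, non-abelian free groups, so $A'B'\simeq A'\times B'$ has trivial centre and contains $\Z^2$. An infinite-order element centralising $A'B'$ would therefore give a copy of $\Z^3$. Hence Theorem~\ref{thm:angles} applies to $A'$ and $B'$ with $k=0$, and we get
\[|h(ab)^mh^{-1}|^2=|ha^mh^{-1}|^2+|hb^mh^{-1}|^2.\]
We conclude by summing over the cosets.
\end{proof}

\section{Two families of retracts.}\label{sec:examples}

In both constructions, a product $A\times B$ is enlarged to $A\times B\times\Z^n$. The new Euclidean factor lets $A$ and $B$ translate in common directions, and the retraction kills $\Z^n$.

\subsection{HNN extensions.}

Fix $n\geq 1$ and set $A=F(a_0,\dots,a_n)$ and $B=F(b_0,\dots,b_n)$. Let $G_n$ be the multiple HNN extension of $A\times B$ with stable letters $s_{ij}$, for $1\leq i,j\leq n$, and relations
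\begin{equation}\label{eq:relations}
s_{ii}\,a_i\,s_{ii}^{-1}=a_ib_i,\qquad\qquad s_{ij}\,(a_ib_j)\,s_{ij}^{-1}=a_ib_j^{-1}\quad\text{for $i\neq j$.}
\end{equation}
Let $\Gamma_n$ be the multiple HNN extension of $A\times B\times\Z^n$ with the same stable letters and relations. Killing $\Z^n$ gives a left inverse to the natural homomorphism $G_n\to\Gamma_n$, so $G_n$ is a retract of $\Gamma_n$.

\begin{proof}[Proof of Corollary~\ref{cor:retract}]
We obtain a classifying space for $G_n$ by attaching $n^2$ annuli to a product of two roses. It is finite and $2$--dimensional. In particular, $G_n$ does not contain $\Z^3$.

\smallskip
{\bf Part~(1).} Let $T_A$ and $T_B$ be the Cayley trees of $A$ and $B$, with edges of length $1$. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$, and set $e_0=0$. Define $\theta\colon A\times B\to\Z^n$ by $\theta(a_i)=e_i$ and $\theta(b_i)=-e_i$. We let $A\times B\times\Z^n$ act on $T_A\times T_B\times\R^n$ by
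\[(g,h,z)\cdot(x,y,v):=\big(gx,\ hy,\ v+\theta(g,h)+z\big).\]
This is the product action precomposed with an automorphism. So it is free, and the quotient $K$ is the product of two roses and an $n$--torus. For $1\leq i,j\leq n$ with $i\neq j$, adding the contributions of the three factors gives
\[|a_i|^2=1+0+1,\qquad |a_ib_i|^2=1+1+0,\qquad |a_ib_j^{\pm 1}|^2=1+1+2.\]

Thus, each relation in~\eqref{eq:relations} conjugates two elements that are represented by closed geodesics of the same length in $K$. We join each such pair of geodesics by a flat annulus. By Lemma~\ref{lem:gluing}, the result is compact and non-positively curved, and its fundamental group is $\Gamma_n$. After subdivision, it is a piecewise Euclidean complex of dimension $n+2$.

\smallskip
{\bf Part~(2).} If $G_n$ were virtually $\CAT$, the function $N$ from Corollary~\ref{cor:average} would satisfy
\[N(a_1)=N(a_1b_1)=N(a_1)+N(b_1)>N(a_1).\]

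\smallskip
{\bf Part~(3).} Suppose that $G_n\leq\Lambda$ and that $\Lambda$ acts geometrically on a $\CAT$ space. By~\eqref{eq:relations}, we have $|a_i|=|a_ib_i|$, and $|a_ib_j|=|a_ib_j^{-1}|$ for $i\neq j$. In view of Remark~\ref{rmk:inner}, this means that
\[(a_i|b_i)=-\tfrac12|b_i|^2\neq 0,\qquad\qquad (a_i|b_j)=0\quad\text{for $i\neq j$.}\]
So the $n\times n$ matrix with entries $(a_i|b_j)$ is invertible. Let $Z\simeq\Z^k$ be as in Theorem~\ref{thm:angles}. That theorem shows that the matrix has rank at most $k$, hence $k\geq n$. Since $A\times B$ has trivial centre, it intersects $Z$ trivially. Therefore $\langle Z,a_1,b_1\rangle\simeq\Z^{k+2}$.
\end{proof}

\subsection{Amalgams.}\label{subsec:amalgams}

Now let $A$ and $B$ be fundamental groups of compact, non-positively curved geodesic spaces. Suppose that we are given homomorphisms $\alpha\colon A\to\Z$ and $\beta\colon B\to\Z$, and elements $a\in A$ and $b\in B$ with $\alpha(a)=\beta(b)=1$.

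For $i=1,2$, let $P_i=A_i\times B_i$ be a copy of $A\times B$, and let $a_i,b_i\in P_i$ be the copies of $a,b$. We define
\begin{equation}\label{eq:amalgam}
G(A,B):=\big\langle\, P_1,P_2\ \big|\ a_1=a_2,\ \ b_1=a_2b_2\,\big\rangle.
\end{equation}
This is an amalgamated product $P_1*_EP_2$ over $E=\langle a_1,b_1\rangle=\langle a_2,b_2\rangle\simeq\Z^2$.

\begin{prop}\label{prop:amalgam}
The group $G(A,B)$ is a retract of a torsion-free $\CAT$ group.
\end{prop}
\begin{proof}
Killing the factor $\Z$ retracts $\Gamma:=(P_1\times\Z)*_EP_2$ onto $G(A,B)$. We show that $\Gamma$ is the fundamental group of a compact non-positively curved space.

Let $A$ and $B$ act freely and geometrically on $\CAT$ spaces $Y_A$ and $Y_B$, scaled so that $|a|=|b|=1$. Let $\ell_a$ and $\ell_b$ be axes of $a$ and $b$. We let $P_1\times\Z$ act on $Y_A\times Y_B\times\R$ by
\[(g,h,z)\cdot(x,y,v):=\big(gx,\ hy,\ v+\alpha(g)+2\beta(h)+z\big).\]
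This action is free and geometric. The elements $a_1$ and $b_1$ translate $\ell_a\times\ell_b\times\R\simeq\R^3$ by the vectors $(1,0,1)$ and $(0,1,2)$, so they preserve the plane spanned by these vectors.

We let $P_2$ act on $Y_A\times Y_B$ by the product action, after multiplying the two metrics by $\sqrt2$ and $\sqrt3$ respectively. The elements $a_2$ and $a_2b_2$ translate the plane $\ell_a\times\ell_b$ by $(\sqrt2,0)$ and $(\sqrt2,\sqrt3)$.

Both pairs of vectors have Gram matrix $\left(\begin{smallmatrix}2&2\\2&5\end{smallmatrix}\right)$. So the two planes are $E$--equivariantly isometric, and one flat torus with fundamental group $E$ maps to both quotient spaces by local isometries. Lemma~\ref{lem:gluing} now provides the required space.
\end{proof}

\begin{rmk}\label{rmk:undistorted}
The homomorphisms $\alpha$ and $\beta$ define a retraction of each $P_i$ onto $E$. Hence $P_1$, $P_2$ and $E$ are retracts of $G(A,B)$. In particular, they are undistorted.
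\end{rmk}

\begin{proof}[Proof of Corollary~\ref{cor:bb}]
Let $A$ and $B$ be free of rank $2$, let $a$ and $b$ be basis elements, and set $G=G(A,B)$. Gluing two products of roses along embedded tori gives a $2$--dimensional classifying space, so $G$ does not contain $\Z^3$. We have $b_1=a_2b_2$ and $b_2=a_1^{-1}b_1$. If $G$ were virtually $\CAT$, Corollary~\ref{cor:average} would give
\[N(b_1)=N(a_2)+N(b_2)>N(b_2)=N(a_1^{-1})+N(b_1)>N(b_1).\]
Given Proposition~\ref{prop:amalgam}, it remains to identify $G$ with a Bestvina--Brady group.

Let $L_1$ be the cone with apex $u$ over a $4$--cycle $(v,w,v',w')$. Let $L_2$ be the cone with apex $v$ over a $4$--cycle $(u,w,u'',w'')$. Gluing them along the triangle $\Delta=uvw$ produces a contractible, $2$--dimensional flag complex $L$ with seven vertices.

The Bestvina--Brady group $BB(L)$ of a simply connected flag complex has a presentation with a generator $xy^{-1}$ for each oriented edge $(x,y)$, and with relations that are each supported on one edge or one triangle \cite{DL}. Comparing these presentations for $L$, $L_1$, $L_2$ and $\Delta$, we see that
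\[BB(L)=BB(L_1)*_{BB(\Delta)}BB(L_2).\]
Since the apex of a cone is a central generator, the two vertex groups are
\[F(vu^{-1},v'u^{-1})\times F(wu^{-1},w'u^{-1})\quad\text{and}\quad F(vu^{-1},u''v^{-1})\times F(wv^{-1},w''v^{-1}).\]
We recover~\eqref{eq:amalgam} by setting $a_1=a_2=vu^{-1}$, $b_1=wu^{-1}$ and $b_2=wv^{-1}$.
\end{proof}

\section{Quasi-isometries.}\label{sec:qi}

This section proves Corollary~\ref{cor:qi}. Let $A$ be the fundamental group of a closed orientable hyperbolic surface. Let $B$ be the fundamental group of a closed hyperbolic $4$--manifold with positive first Betti number; such manifolds exist by \cite{Millson}. We choose $\alpha,\beta,a,b$ as in Subsection~\ref{subsec:amalgams} and set
\[G:=G(A,B)=P_1*_EP_2,\qquad\qquad M:=\HH^2\times\HH^4.\]

We will show that every group quasi-isometric to $G$ contains the same configuration of commuting subgroups as $G$. The strategy of first showing that quasi-isometries permute the vertex spaces, and then studying their stabilisers, follows Kapovich--Leeb \cite{KaL97} and Mosher--Sageev--Whyte \cite{MSW}.

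\subsection{Coarse separation.}

The next lemma is a standard instance of coarse Alexander duality. We give a proof based on two classical facts of dimension theory \cite[Chapter~VI]{HW}:
\begin{itemize}
\item every map from a compact metrisable space of dimension $<m$ to $S^m$ is null-homotopic;
\item (Borsuk) if a compact set $C\subseteq S^m\setminus\{x,y\}$ is null-homotopic in $S^m\setminus\{x,y\}$, then $x$ and $y$ lie in the same component of $S^m\setminus C$.
\end{itemize}

\begin{lem}\label{lem:separation}
For every $L\geq 1$, there is $R\geq 0$ with the following property. Let $W\subseteq M$ be a closed subset that, with the metric restricted from $M$, admits an $L$--quasi-isometric embedding in $\R^2$. Then any two points of $M\setminus\mathcal{N}_R(W)$ are joined by a path in $M\setminus W$.
\end{lem}
\begin{proof}
In this proof, \emph{uniformly bounded} means bounded in terms of $L$ alone. Let $\phi\colon W\to\R^2$ be the embedding. Averaging it with a partition of unity subordinate to unit balls changes it by a uniformly bounded amount, so we can assume that $\phi$ is continuous. It is then proper.

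Tile $\R^2$ by equilateral triangles of side $1$, and let $K$ be the union of the closed triangles that meet $\phi(W)$. For each vertex $p$ of $K$, choose $\psi(p)\in W$ with $d(\phi\psi(p),p)\leq 1$. Extend $\psi$ over edges by geodesics, and over triangles by geodesic coning. Since balls in $M$ are convex, the images of the triangles have uniformly bounded diameter. We obtain a proper continuous map $\psi\colon K\to M$ and a constant $R=R(L)$ such that $\psi(K)\subseteq\mathcal{N}_R(W)$ and $d(\psi\phi(w),w)\leq R$ for all $w\in W$. The geodesic homotopy from the inclusion of $W$ to $\psi\phi$ is proper and takes place in $\mathcal{N}_R(W)$.

Now let $x,y\in M\setminus\mathcal{N}_R(W)$, and pass to one-point compactifications, noting that $M^+\simeq S^6$. The inclusion $W^+\to M^+\setminus\{x,y\}$ is homotopic to a map that factors through $K^+$. The space $K^+$ is a closed subset of $S^2$, while $M^+\setminus\{x,y\}$ is homotopy equivalent to $S^5$. So the inclusion is null-homotopic, and $x$ and $y$ lie in the same component of the open set $M^+\setminus W^+=M\setminus W$.
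\end{proof}

\subsection{Vertex cosets.}

Let $T$ be the Bass--Serre tree of $G=P_1*_EP_2$. Let $e_0$ be the edge whose endpoints $v_1,v_2$ have stabilisers $P_1,P_2$. For an edge $e$ and a vertex $v$ of $T$, we set
\[E_e:=\{g\in G\mid ge_0=e\},\qquad\qquad P_v:=\{g\in G\mid v\text{ is an endpoint of }ge_0\}.\]
The sets $E_e$ are the left cosets of $E$. The sets $P_v$ are the left cosets of $P_1$ and $P_2$, and each element of $G$ lies in exactly two of them.

Removing the interior of $e$ leaves two components of $T$. We divide $G\setminus E_e$ into two \emph{sides}, according to the component that contains $ge_0$. Fix a finite generating set of $G$ contained in $P_1\cup P_2$. Adjacent elements of the Cayley graph then determine edges of $T$ with a common endpoint, so every path from one side to the other meets $E_e$.

\begin{lem}\label{lem:vertex}
For every $L\geq 1$, there is $D\geq 0$ such that the image of each $L$--quasi-isometric embedding $f\colon M\to G$ is contained in $\mathcal{N}_D(P_v)$ for some vertex $v$.
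\end{lem}
\begin{proof}
For an edge $e$, let $W_e$ be the closure of $f^{-1}(\mathcal{N}_{2L}(E_e))$. By Remark~\ref{rmk:undistorted}, it embeds quasi-isometrically in $\R^2$, with constants that depend only on $L$. Let $R$ be the resulting constant from Lemma~\ref{lem:separation}.

Consider a path in $M\setminus W_e$, and subdivide it so that consecutive points are at distance $\leq 1$. Their images are at distance $\leq 2L$ from each other and at distance $>2L$ from $E_e$, so they lie on the same side of $E_e$. Lemma~\ref{lem:separation} thus shows that $f$ maps all of $M\setminus\mathcal{N}_R(W_e)$ to a single side. We call this side \emph{positive} and orient $e$ towards it. For a constant $D=D(L)$, every point of $f(M)$ on the negative side lies in $\mathcal{N}_D(E_e)$.

Suppose that every vertex of $T$ has an outgoing edge. Then there is a ray $e_1,e_2,\dots$ all of whose edges point towards its end. A given point $g\in f(M)$ lies on the negative side of $E_{e_m}$ for all large $m$. So the ball of radius $D$ around $g$ meets infinitely many of the pairwise disjoint sets $E_{e_m}$, which is impossible.

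Hence there is a vertex $v$ all of whose edges are incoming. Each point of $f(M)\setminus P_v$ lies on the negative side of $E_e$ for some edge $e$ at $v$. It is therefore within distance $D$ of $E_e\subseteq P_v$.
\end{proof}

\begin{cor}\label{cor:permute}
For every $L\geq 1$, there is $D\geq 0$ with the following property. For each $L$--quasi-isometry $f\colon G\to G$ and each vertex $v$, there is a unique vertex $w$ with $f(P_v)\approx P_w$. Moreover, these two sets are at Hausdorff distance $\leq D$.
\end{cor}
\begin{proof}
First, note that $P_v$ is not contained in a bounded neighbourhood of $P_{v'}$ if $v\neq v'$. Indeed, every path between these two cosets meets $E_e$, where $e$ is the first edge from $v$ to $v'$, and $E$ has infinite index in $P_1$ and $P_2$. This gives uniqueness.

The cosets $P_v$ are uniformly quasi-isometric to $M$, by Remark~\ref{rmk:undistorted}. Let $\overline f$ be a quasi-inverse of $f$. By Lemma~\ref{lem:vertex}, the set $f(P_v)$ lies in a uniform neighbourhood of some $P_w$, and $\overline f(P_w)$ lies in a uniform neighbourhood of some $P_{v'}$. The first paragraph forces $v'=v$. So $P_w$ also lies in a uniform neighbourhood of $f(P_v)$.
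\end{proof}

\subsection{Groups in the quasi-isometry class.}

We chose the space $M$ because of the following known rigidity properties.

\begin{thm}\label{thm:rigidity}
\begin{enumerate}
\item[]
\item Every quasi-isometry of $M$ is at bounded distance from the product of a quasi-isometry of $\HH^2$ and a quasi-isometry of $\HH^4$.
\item Every finitely generated group quasi-isometric to $M$ acts geometrically on $M$.
\item If a group acts geometrically on $M$, then the subgroup acting trivially on either factor acts geometrically on the other factor.
\end{enumerate}
\end{thm}

Part~(1) is a case of \cite[Theorem~1.1.2]{KlL97}. Part~(2) holds for all symmetric spaces of non-compact type; see \cite{KlL01}, which builds on the work of Sullivan, Tukia, Gabai and Casson--Jungreis for real hyperbolic spaces. Part~(3) says that uniform lattices in $\isom\HH^2\times\isom\HH^4$ are reducible. This follows from Margulis' arithmeticity theorem, because $\mathfrak{so}(2,1)$ and $\mathfrak{so}(4,1)$ have non-isomorphic simple complexifications; see \cite[Section~5.6]{Morris}.

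\begin{proof}[Proof of Corollary~\ref{cor:qi}]
By Proposition~\ref{prop:amalgam}, the group $G$ is a retract of a torsion-free $\CAT$ group. Suppose that there is a quasi-isometry $q\colon G\to\Lambda$, where $\Lambda$ acts geometrically on a $\CAT$ space.

Conjugating by $q$ turns the left translations of $\Lambda$ into quasi-isometries of $G$ with uniform constants. By Corollary~\ref{cor:permute}, we obtain an action of $\Lambda$ on the vertex set of $T$, and a constant $D$, such that $\lambda q(P_v)$ and $q(P_{\lambda v})$ are at Hausdorff distance $\leq D$ for all $\lambda$ and $v$. For $i=1,2$, let $\Lambda_i\leq\Lambda$ be the stabiliser of $v_i$.

\smallskip
{\bf Claim~1:} \emph{we have $q(P_i)\approx\Lambda_i$.}

\smallskip\noindent
\emph{Proof of Claim~1.} If $\lambda\in\Lambda_i$, then $\lambda q(1)$ is within distance $D$ of $q(P_i)$. So $\Lambda_i$ lies in a bounded neighbourhood of $q(P_i)$.

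Conversely, if $\lambda\in q(P_i)$, then $q(P_{\lambda^{-1}v_i})$ meets the ball of radius $D$ around the identity. This ball has finite preimage in $G$, so there are only finitely many possibilities for the vertex $\lambda^{-1}v_i$. Hence $q(P_i)$ is covered by finitely many right cosets of $\Lambda_i$.
\hfill$\blacksquare$

\smallskip
By Lemma~\ref{lem:coarse}(3), the group $\Lambda_i$ is finitely generated and $q|_{P_i}$ is at bounded distance from a quasi-isometry $q_i\colon P_i\to\Lambda_i$. By Theorem~\ref{thm:rigidity}(2), we can fix a geometric action of $\Lambda_i$ on $M$.

\smallskip
{\bf Claim~2:} \emph{there are commuting, finitely generated subgroups $A_i',B_i'\leq\Lambda_i$ such that $q(A_i)\approx A_i'$, $q(B_i)\approx B_i'$, and $A_i'B_i'$ has finite index in $\Lambda_i$.}

\smallskip\noindent
\emph{Proof of Claim~2.} To begin with, let $A_i'$ and $B_i'$ be the kernels of the actions of $\Lambda_i$ on $\HH^4$ and $\HH^2$, respectively. By Theorem~\ref{thm:rigidity}(3), they act geometrically on $\HH^2$ and $\HH^4$, respectively. So they are finitely generated, and their product has finite index in $\Lambda_i$.

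Through orbit maps, $q_i$ induces a quasi-isometry of $M$. By Theorem~\ref{thm:rigidity}(1), this takes each slice $\HH^2\times\{y\}$ to a set at finite Hausdorff distance from such a slice. The orbits of $A_i$ and $A_i'$ are at finite Hausdorff distance from these slices, so $q(A_i)\approx A_i'$. In the same way, $q(B_i)\approx B_i'$.

The subgroups $A_i'$ and $B_i'$ are normal in $\Lambda_i$, so their commutators lie in the finite group $A_i'\cap B_i'$. Thus each generator of $B_i'$ has finitely many $A_i'$--conjugates, and a finite-index subgroup of $A_i'$ centralises $B_i'$. We replace $A_i'$ with this subgroup.
\hfill$\blacksquare$

\smallskip
{\bf Claim~3:} \emph{the subgroup $H_i:=A_i'B_i'$ has finite centraliser in $\Lambda$.}

\smallskip\noindent
\emph{Proof of Claim~3.} If $\lambda$ centralises $H_i$, then $\lambda H_i=H_i\lambda\approx H_i$. Since $H_i\approx q(P_i)$, it follows that $\lambda v_i=v_i$, that is, $\lambda\in\Lambda_i$. As an isometry of $M$, the element $\lambda$ commutes with a cocompact group, so it has bounded displacement. The only such isometry of $\HH^2\times\HH^4$ is the identity. Hence $\lambda$ lies in the finite kernel of the action of $\Lambda_i$ on $M$.
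\hfill$\blacksquare$

\smallskip
Theorem~\ref{thm:angles} now gives, for $i=1,2$,
\begin{equation}\label{eq:orthogonal}
(x|y)=0\qquad\text{for all $x\in A_i'$ and $y\in B_i'$.}
\end{equation}

Since $E=P_1\cap P_2$, Lemma~\ref{lem:coarse} shows that $q(E)\approx\Lambda_1\cap\Lambda_2$, and that $\Lambda_1\cap\Lambda_2$ is finitely generated and quasi-isometric to $\Z^2$. It therefore has a finite-index subgroup $E'\simeq\Z^2$ (see \cite{DK}). Another application of Lemma~\ref{lem:coarse}(2) yields
\[E'\cap A_i'\approx q(E\cap A_i)=q(\langle a_i\rangle),\qquad\qquad E'\cap B_i'\approx q(E\cap B_i)=q(\langle b_i\rangle).\]
These four subgroups of $E'$ are infinite cyclic, by Lemma~\ref{lem:coarse}(3), so each spans a line in the plane $E'\otimes\R$. We compare the lines using Lemma~\ref{lem:coarse}(1). Since $a_1=a_2$, the subgroups $E'\cap A_1'$ and $E'\cap A_2'$ span the same line $\ell$. Since $\langle b_1\rangle\cap\langle b_2\rangle$ is trivial, the subgroups $E'\cap B_1'$ and $E'\cap B_2'$ span distinct lines.

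By~\eqref{eq:orthogonal}, both of the latter lines are orthogonal to $\ell$ for the positive-definite inner product of Remark~\ref{rmk:inner}. This is impossible in a plane.
\end{proof}

\section{Retracts of cubulated groups.}\label{sec:cubical}

We finish by proving Theorem~\ref{thm:cubical}. A virtually abelian subgroup is \emph{highest} if none of its finite-index subgroups lies in a virtually abelian subgroup of larger rank. We rely on the following three results.

\begin{thm}\label{thm:cubical-tools}
\begin{enumerate}
\item[]
\item If a group acts geometrically on a $\CAT$ cube complex, then each highest virtually abelian subgroup acts geometrically on a convex subcomplex \cite{WW}.
\item If an $m$--dimensional crystallographic group is cocompactly cubulated, then its point group is conjugate in ${\rm GL}_m(\R)$ to a group of signed permutation matrices \cite{Hagen}.
\item There is an infinite simple group $S$ acting freely and cocompactly on a product $T\times T'$ of two locally finite regular trees, preserving the factors \cite{BM}.
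\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:cubical}]
Let $S$ be as in Theorem~\ref{thm:cubical-tools}(3). The stabiliser of a vertex $v\in T'$ acts freely and cocompactly on $T\times\{v\}$. So some $\sigma\in S$ translates a line in $T\times\{v\}$ by an integer $m\geq 1$. This line is a convex subcomplex.

Let $\rho$ be the automorphism of $\Z^3$ given by $e_1\mapsto e_2\mapsto e_3\mapsto-e_1$. Its characteristic polynomial is $x^3+1=(x^2-x+1)(x+1)$. The subgroups $U:=\ker(\rho^2-\rho+1)$ and $U':=\ker(\rho+1)$ are $\rho$--invariant, they have ranks $2$ and $1$, and $U\oplus U'$ has finite index in $\Z^3$. Consider the groups
\[H:=U\rtimes_\rho\langle s\rangle\ \leq\ \widehat H:=(U\oplus U')\rtimes_\rho\langle s\rangle,\]
where $s$ has infinite order, and the amalgams
\[G:=H*_{s=\sigma}S,\qquad\qquad\Gamma:=\widehat H*_{s=\sigma}S.\]
Killing $U'$ retracts $\Gamma$ onto $G$.

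We let $\widehat H$ act on the standard cubing of $\R^3\times\R$, with $U\oplus U'$ translating the first factor and $s\cdot(x,t)=(\rho x,t+m)$. This action is free and cocompact, and $s$ translates the convex subcomplex $\{0\}\times\R$ by $m$. So a circle of length $m$ maps by combinatorial local isometries to the quotients by $\widehat H$ and by $S$, representing $s$ and $\sigma$. By Lemma~\ref{lem:gluing}, the group $\Gamma$ is the fundamental group of a compact non-positively curved cube complex.

Suppose that a finite-index subgroup $G'\leq G$ is cocompactly cubulated. Since $S$ is infinite and simple, it is contained in $G'$. In particular, $s$ lies in $H':=H\cap G'$. The group $H'$ is a $3$--dimensional crystallographic group, acting on $(U\otimes\R)\times\R$. It is highest in $G'$, because $G$ has a $3$--dimensional classifying space and so does not contain $\Z^4$. By parts~(1) and~(2) of Theorem~\ref{thm:cubical-tools}, the linear part of $s$ is conjugate to a $3\times 3$ signed permutation matrix.

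This linear part rotates $U\otimes\R$ by $\pi/3$ and fixes the last coordinate, so its trace is $2$. However, a permutation of three coordinates fixes $0$, $1$ or $3$ of them. The trace of a $3\times 3$ signed permutation matrix is therefore $0$, $\pm1$ or $\pm3$, a contradiction.
\end{proof}

\end{document}
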